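\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\widetilde X}
\newcommand{\Sys}{\mathfrak S}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{A sharp volume entropy inequality for $2$-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Volume entropy, $\ell^2$-Betti numbers, cost, $k$-free groups, systolic area}

\begin{abstract}
Let $X$ be a finite connected piecewise Riemannian $2$-complex whose fundamental group $G$ has one end. We prove that its volume entropy satisfies the curvature-free inequality $h(X)^2\Area(X)\geq 2\pi\, b_1^{(2)}(G)$, where $b_1^{(2)}$ is the first $\ell^2$-Betti number. This extends Katok's inequality from closed surfaces to $2$-complexes, with its optimal constant. As an application we compute the minimal volume entropy of all surface amalgam groups and of their free products. We also prove that $h(X)^2\Area(X)\geq k/200$ whenever $\pi_1X$ is $k$-free but not free, $k\geq 2$. The order of growth in $k$ is optimal.
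\end{abstract}

\maketitle

\section{Introduction}

We study how much growth a group forces on the $2$-complexes that realize it. Throughout, the $2$-complex $X$ is finite, connected and piecewise Riemannian. It may have edges that lie in no triangle. Its fundamental group $G$ acts on the universal cover $\tX$, and its \emph{volume entropy} is
\[
h(X)=\lim_{L\to\infty}\frac1L\log\#\{g\in G\mid d(x_0,gx_0)\leq L\},
\]
where $x_0\in\tX$ is any point. The \emph{minimal volume entropy} of a finitely presented group is the scale-free quantity
\[
\omega(G):=\inf_{\pi_1X=G}h(X)\sqrt{\Area(X)},
\]
see \cite{BM21,BC21}. The model lower bound is Katok's inequality \cite{Kat82}: a closed surface $S$ of negative Euler characteristic satisfies
\begin{equation}\label{eq:Katok}
h(S)^2\Area(S)\geq 2\pi|\chi(S)|,
\end{equation}
with equality in constant curvature. Its proof relies on uniformization, and its extension to higher dimensions \cite{BCG95} relies on a fundamental class. A general $2$-complex has neither. Babenko and Sabourau \cite{BS21} and Bregman and Clay \cite{BC21} obtained positive lower bounds under assumptions on the growth of subgroups. Recall that a group is \emph{$k$-free} if all its $k$-generated subgroups are free. Balacheff and Pitsch \cite{BP23} proved that
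\begin{equation}\label{eq:BP}
\omega(G)^2\geq (3\log2)^2/32\simeq 0.135
\end{equation}
when $G$ is $2$-free, freely indecomposable and of rank at least $3$. None of these bounds for complexes recovers \eqref{eq:Katok}.

We show that \eqref{eq:Katok} holds for $2$-complexes once $|\chi|$ is replaced by the first $\ell^2$-Betti number $b_1^{(2)}$, and the free part of the group is set aside. The proof gives more. Denote by $\cost(G)$ the cost of the Bernoulli action of an infinite group $G$; the definition is recalled in Section~\ref{sec:cells}. By \cite[Corollaire 3.23]{Gab02} we have $\cost(G)-1\geq b_1^{(2)}(G)$.

\begin{theorem}\label{th:main}
Let $G=G_1\ast\dots\ast G_m\ast\FF_r$ be a finitely presented group, where each $G_i$ is one-ended and $\FF_r$ is free of rank $r$. Then
\[
\omega(G)^2\ \geq\ 2\pi\sum_{i=1}^m\big(\cost(G_i)-1\big)\ \geq\ 2\pi\sum_{i=1}^m b_1^{(2)}(G_i).
\]
\end{theorem}

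By the theorems of Grushko and Stallings, every torsion-free finitely presented group has such a decomposition. The factor $\FF_r$ cannot contribute, since $\omega(\FF_r)=0$.

For a single factor the statement reads: {\it every $2$-complex $X$ with one-ended fundamental group $G$ satisfies}
\[
h(X)^2\Area(X)\geq 2\pi\, b_1^{(2)}(G).
\]
For a closed surface $b_1^{(2)}=|\chi|$, so we recover \eqref{eq:Katok} and the constant $2\pi$ is optimal. No assumption is made on asphericity, homology or subgroup growth. If a one-ended group has a presentation with $p$ generators and $q$ relations, then $b_1^{(2)}\geq p-q-1$, so that $h(X)^2\Area(X)\geq2\pi(p-q-1)$ for every $2$-complex $X$ realizing it. By \cite{AN12,AW13}, the rank gradient of a one-ended residually finite group, along any chain of finite index normal subgroups with trivial intersection, is likewise at most $\omega(G)^2/2\pi$.

Theorem \ref{th:main} is an equality for many groups besides surface groups. Take finitely many compact connected surfaces of negative Euler characteristic and finitely many circles. Attach each boundary component to one of the circles by a covering map, so that each circle is covered with total degree at least $2$. If the resulting space is connected we call it a \emph{surface amalgam}.

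\begin{corollary}\label{cor:amalgam}
If $X_1,\dots,X_m$ are surface amalgams, then
\[
\omega(\pi_1X_1\ast\dots\ast\pi_1X_m\ast\FF_r)^2=2\pi\sum_{i=1}^m|\chi(X_i)|.
\]
\end{corollary}

For instance, if $p\geq3$ and all $n_i\geq2$, the group $\langle a_1,\dots,a_p\mid a_1^{n_1}\cdots a_p^{n_p}\rangle$ has $\omega^2=2\pi(p-2)$. This is the least possible value for a one-ended one-relator group on $p$ generators. We know of no earlier computation of a non-zero value of $\omega$ beyond surface groups.

A second consequence concerns the \emph{systolic area} $\Sys_1(G)$, the infimum of $\Area(X)$ over the $2$-complexes with fundamental group $G$ whose non-contractible loops all have length at least $1$. Katz and Sabourau \cite{KS05} proved the lower bound $(\pi-o(1))g/\log^2g$ for orientable surfaces of genus $g$. It extends to groups with the same constant.

\begin{corollary}\label{cor:sys}
For one-ended finitely presented groups $G$ with $c=\cost(G)-1\to\infty$,
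\[
\Sys_1(G)\geq\Big(\frac\pi2-o(1)\Big)\frac{c}{\log^2c}.
\]
\end{corollary}

Theorem \ref{th:main} says nothing about groups of cost one. For $k$-free groups we have a complementary estimate, which extends \eqref{eq:BP} to larger $k$ and needs no indecomposability assumption.

\begin{theorem}\label{th:kfree}
Let $k\geq2$. Every finitely presented group $G$ which is $k$-free but not free satisfies
\[
\omega(G)^2\geq k/200.
\]
\end{theorem}

The closed non-orientable surface of Euler characteristic $1-k$ has a $k$-free fundamental group with $\omega^2=2\pi(k-1)$, so the order of growth is optimal. The constant is not, and for $k\leq27$ it is smaller than the one in \eqref{eq:BP}. Theorem \ref{th:main} gives the optimal bound $2\pi(k-1)$ for one-ended $k$-free one-relator groups, as these need at least $k+1$ generators. We cannot prove this bound for all non-free $k$-free groups. Nor do we know whether Theorem \ref{th:main} has a version for balls of each finite radius, such as Chodosh and Vikman \cite{CV26} recently found for surfaces.

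To prove Theorem \ref{th:main} we cut $\tX$ into random cells. Three cells meet at no more than about $h^2/\pi$ points per unit area, and we show that each such point accounts for at most half a generator. The cells are defined by the exponential shifts of \cite{MPX13}. They are a discrete form of the low-intensity Poisson--Voronoi tessellations of \cite{BCP22,DCELU23}, which were applied to cost in \cite{FMW23}. Partitions of a similar kind are used in \cite{Zha26} to bound simplicial volume. Removing edges by collapses is the mechanism behind the treeability of planar groups \cite{CGMT21}, and we schedule our local moves as in \cite{EL10}. The proof of Theorem \ref{th:kfree} combines incompressible graphs, used as in \cite{BP23}, with the minimal separating sets of \cite{Pap20} and the dependent elements of \cite{RV21}.

\section{Geometry of random cells in $2$-complexes}\label{sec:cells}

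Let $X$ be a $2$-complex with infinite fundamental group $G$. Fix $x_0\in\tX$ and $s>h(X)$, so that
\begin{equation}\label{eq:series}
\sum_{g\in G}e^{-s\,d(x_0,gx_0)}<\infty.
\end{equation}
In this section we define the cells and estimate how often three of them meet.

Let $\xi=(\xi_g)_{g\in G}$ be independent exponential variables of mean one. The group acts by $(\gamma\xi)_g=\xi_{\gamma^{-1}g}$; this is the Bernoulli action. By a \emph{random} object we always mean an equivariant measurable function of $\xi$, defined almost surely. The \emph{density} of a random family $\mathcal F$ of finite non-empty subsets of $G$ is
\[
\E\sum_{\sigma\in\mathcal F,\ \sigma\ni1}\frac1{\#\sigma}.
\]
A random function $M:G\times G\to[0,\infty]$ satisfies $\E M(1,g)=\E M(g^{-1},1)$, and so $\E\sum_gM(1,g)=\E\sum_gM(g,1)$. This is the \emph{mass transport principle}. It allows double counting with densities just as with finite cardinalities.

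For a random simplicial complex $L$ with vertices in $G$, we write $e(L)$ and $t(L)$ for the densities of its edges and of its triangles. In these terms $\cost(G)$ is the infimum of $e(H)$ over the connected random graphs $H$ with vertex set $G$, see \cite{Gab00}.

Set $f_g(x)=s\,d(x,gx_0)$ and $F_g=f_g+\log\xi_g$. The \emph{cell} of $g$ is
\[
V_g:=\{x\in\tX\mid F_g(x)\leq F_{g'}(x)\text{ for all }g'\in G\}.
\]
Let $K$ be the $2$-skeleton of the nerve of the cells. Its simplices are the sets of one, two or three elements of $G$ whose cells have a common point.

\begin{proposition}\label{prop:cells}
Almost surely the non-empty cells are compact and connected, and they form a locally finite cover of $\tX$. Moreover $e(K)<\infty$.
\end{proposition}

\begin{proof}
If $F_g\leq F_1$ at some point of $B(x_0,R)$, then $\xi_g\leq\xi_1e^{2sR}e^{-s\,d(x_0,gx_0)}$. Given $\xi_1$, these events are independent for $g\neq1$, and by \eqref{eq:series} their probabilities sum to at most a constant times $\xi_1$. So the number $N_R$ of such $g$ satisfies $\E N_R^2<\infty$. Hence the cells form a locally finite closed cover. Take $R$ so large that the translates of $B(x_0,R)$ cover $\tX$. Mass transport then gives $e(K)\leq\E N_R^2$.

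If $V_g$ meets $B(\gamma x_0,R)$, then $\xi_\gamma\geq\xi_ge^{-2sR}e^{s\,d(gx_0,\gamma x_0)}$. Given $\xi_g$, the probabilities of these events are summable over $\gamma$, by \eqref{eq:series} and the bound $e^{-u}\leq1/u$. So $V_g$ is bounded.

Finally, let $x\in V_g$, and let $y$ lie on a shortest path from $gx_0$ to $x$. For every $g'$,
\[
F_g(y)=F_g(x)-s\,d(x,y)\leq F_{g'}(x)-s\,d(x,y)\leq F_{g'}(y).
\]
So $V_g$ contains this path and is connected.
\end{proof}

Almost surely each point $gx_0$ lies in exactly one cell. We denote its label by $\phi(g)$, and obtain a random map $\phi$ from $G$ to the vertex set of $K$. All chains below are finite, with coefficients in $\Z/2$. An edge \emph{crosses} a partition if its ends lie in different parts.

\begin{proposition}\label{prop:nerve}
The complex $K$ is connected and locally finite, and $H_1(K;\Z/2)=0$. If a partition of its vertices into two parts is crossed by finitely many edges of $K$, then its pull-back by $\phi$ is crossed by finitely many edges of any locally finite Cayley graph of $G$.
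\end{proposition}

\begin{proof}
The first two properties follow from Proposition \ref{prop:cells}. Let $c$ be a $1$-cocycle on $K$. Glue the spaces $V_g\times\Z/2$ by identifying $(x,a)\in V_g\times\Z/2$ with $(x,a+c(g,g'))\in V_{g'}\times\Z/2$. Each point has a neighborhood that meets only the cells containing this point, so the result is a double cover of $\tX$. It has a section, and this section is constant on each $V_g$ by connectedness. Thus $c$ is a coboundary. So $H^1(K;\Z/2)$ vanishes, and therefore so does $H_1(K;\Z/2)$.

For a partition as in the statement, the unions of the cells of each part are two closed sets that cover $\tX$ and have compact intersection. If a Cayley edge $\{g,ga\}$ crosses the pulled-back partition, a shortest path from $gx_0$ to $gax_0$ meets this intersection. This happens for finitely many edges only.
\end{proof}

The optimal constant comes from the next lemma, which is proved like Hurwitz's version of the isoperimetric inequality.

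\begin{lemma}\label{lem:triangle}
Three independent points with the same law on the unit circle span a triangle of expected area at most $3/(2\pi)$.
\end{lemma}

\begin{proof}
The law is the image of Lebesgue measure under a map $z:\R/\Z\to S^1\subset\mathbb C$ whose argument is non-decreasing on $[0,1)$. Let $o(t_1,t_2,t_3)=\pm1$ denote the cyclic orientation of three parameters. The triangle with vertices $z_j=z(t_j)$ has area
\[
\tfrac12\,o(t_1,t_2,t_3)\,\mathrm{Im}(\bar z_1z_2+\bar z_2z_3+\bar z_3z_1).
\]
For $u\in(0,1)$ we have $\int o(t,t+u,t_3)\,dt_3=1-2u$. Write $z(t)=\sum c_ne^{2\pi int}$, where $\sum|c_n|^2=1$. By cyclic symmetry the expected area equals
\[
\frac32\int_0^1(1-2u)\sum_n|c_n|^2\sin(2\pi nu)\,du=\frac3{2\pi}\sum_{n\neq0}\frac{|c_n|^2}{n}\leq\frac3{2\pi}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:triple}
We have $t(K)\leq s^2\Area(X)/\pi$.
\end{proposition}

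\begin{proof}
For $\sigma=\{g_1,g_2,g_3\}$ put $V_\sigma=V_{g_1}\cap V_{g_2}\cap V_{g_3}$. If $V_\sigma$ meets the $1$-skeleton of $\tX$, then the pair $(\log\xi_{g_2}-\log\xi_{g_1},\log\xi_{g_3}-\log\xi_{g_1})$ lies in a fixed countable union of Lipschitz curves in $\R^2$. This has probability zero. Let $D\subset\tX$ consist of one lift of each open triangle of $X$. By mass transport,
\[
t(K)\leq\sum_\sigma\E\,\#(D\cap V_\sigma).
\]

A point $x$ lies in $V_\sigma$ exactly when there is $u\in\R$ with $\log\xi_{g_i}=u-f_{g_i}(x)$ for $i=1,2,3$ and $\log\xi_g\geq u-f_g(x)$ for all other $g$. The map $(x,u)\mapsto(u-f_{g_i}(x))_{i}$ from $D\times\R$ to $\R^3$ is Lipschitz. Its Jacobian is $2\Delta_\sigma(x)$, where $\Delta_\sigma(x)$ is the area of the triangle with vertices $\nabla f_{g_i}(x)$ in the tangent plane at $x$. The variable $\log\xi_g$ has density $e^y\exp(-e^y)$, and exceeds $y$ with probability $\exp(-e^y)$. Put
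\[
\Sigma(x)=\sum_ge^{-f_g(x)},\qquad p_g(x)=e^{-f_g(x)}/\Sigma(x).
\]
The area formula \cite[3.2.5]{Fed69} yields
\[
\E\,\#(D\cap V_\sigma)=\int_D\int_\R2\Delta_\sigma\,e^{3u-f_{g_1}-f_{g_2}-f_{g_3}}\exp(-e^u\Sigma)\,du\,dx=4\int_D\Delta_\sigma\,p_{g_1}p_{g_2}p_{g_3}\,dx.
\]
At almost every $x\in D$ all the gradients $\nabla f_g(x)$ exist and have norm $s$. Choose $g$ with probability $p_g(x)$ and apply Lemma \ref{lem:triangle} to $\nabla f_g(x)/s$. Each $\sigma$ has six orderings, so
\[
\sum_\sigma\Delta_\sigma\,p_{g_1}p_{g_2}p_{g_3}\leq\frac16\cdot\frac{3s^2}{2\pi}=\frac{s^2}{4\pi}.
\]
Integrating over $D$ gives the result.
\end{proof}

\section{Topology of random $2$-complexes}

We keep the notation of Section \ref{sec:cells}. The following statement is the combinatorial half of the argument.

\begin{theorem}\label{th:cost}
Suppose that $G$ is generated by finitely generated one-ended subgroups $G_1,\dots,G_m$ together with elements $a_1,\dots,a_r$. Then
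\[
\cost(G)\leq m+r+t(K)/2.
\]
\end{theorem}

Combining it with Proposition \ref{prop:triple} and letting $s$ decrease to $h(X)$, we get
\[
\cost(G)\leq m+r+\frac{h(X)^2\Area(X)}{2\pi}.
\]
Suppose that $G=G_1\ast\dots\ast G_m\ast\FF_r$ with $m\geq1$. The Bernoulli action of $G$ is essentially free and restricts to the Bernoulli action of each factor. Cost is additive on free products \cite[Th\'eor\`eme IV.15]{Gab00} and $\cost(\Z)=1$, so $\cost(G)=\sum_i\cost(G_i)+r$. Theorem \ref{th:main} follows, the case $m=0$ being empty.

We prove Theorem \ref{th:cost} by simplifying $K$ with local moves. A \emph{move} has a finite \emph{support} $S\subset G$, and deletes a prescribed non-empty set of edges and triangles with all their vertices in $S$. It is \emph{available} under a condition that involves only the simplices meeting $S$, and that requires the simplices to be deleted to be present. Moves with disjoint supports do not affect each other.

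\begin{lemma}\label{lem:moves}
Fix a locally finite random complex $L$ and a countable $G$-invariant set of moves. There are random complexes $L=L_0\supset L_1\supset\cdots$, each obtained from the previous one by available moves with disjoint supports, such that no move is available in $L_\infty=\bigcap L_n$.
\end{lemma}

\begin{proof}
List the pairs $(M,I)$, where $M$ is a move and $I$ is an interval with rational ends, so that each pair occurs infinitely often. Let $S$ be the support of $M$. At the step $(M,I)$ perform every available translate $gM$ such that $\xi_g\in I$ and $\xi_{g'}\notin I$ for all $g'\neq g$ with $g'S\cap gS\neq\emptyset$. This rule is equivariant and the supports used are disjoint. The $\xi_g$ are almost surely distinct, so each move is attempted infinitely often. By local finiteness, a move available in $L_\infty$ would be available at all late steps. It would then have been performed, a contradiction.
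\end{proof}

The \emph{degree} of an edge is the number of triangles containing it. A \emph{collapse} is the move that deletes an edge of degree one together with its triangle; its support is this triangle.

\begin{lemma}\label{lem:half}
Let $L$ be a locally finite random $2$-complex with $t(L)<\infty$. Assume that all its edges have degree at least $2$ and that it has no non-zero $2$-cycle. For every $\eps>0$ its $1$-skeleton contains a random graph $H$ that has the same vertices and the same connected components, and satisfies $e(H)\leq t(L)/2+\eps$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. For a random subcomplex $L'$, let $p(L')$ be the density of its edges counted with the weight $\frac12\max(\deg-2,0)$, and put
\[
\Psi(L')=e(L')-(1-\delta)\,t(L')+p(L').
\]
All degrees in $L$ are at least $2$, so $p(L)=\frac32t(L)-e(L)$. Therefore $\Psi(L)=(\frac12+\delta)\,t(L)$.

We use collapses and one further kind of move. Call two triangles \emph{neighbors} if they share an edge of degree exactly $2$. Let $Q$ be a finite set of triangles which is connected for this relation, and choose a spanning tree of $Q$. It corresponds to $\#Q-1$ edges of degree $2$. The move deletes these edges and all the triangles of $Q$, and its support is the vertex set of $Q$. It is available when
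\begin{itemize}
\item either $\#Q\geq1/\delta$,
\item or the triangles of $Q$ contain two distinct edges of degree at least $3$.
\end{itemize}

Neither kind of move separates the ends of a deleted edge. This is clear for a collapse. For the second kind, root the tree. Each deleted edge then joins a triangle to its parent, and the two other sides of this triangle are either kept or join it to its children. By induction from the leaves, the ends of each deleted edge remain connected inside the support.

Neither kind of move increases $\Psi$. By mass transport it suffices to check the effect of one move on the corresponding finite count. A collapse changes it by at most $-1+(1-\delta)<0$. A move of the second kind changes the first two terms by
\[
-(\#Q-1)+(1-\delta)\#Q=1-\delta\,\#Q,
\]
and does not increase the third. If $\#Q\geq1/\delta$ we are done. Otherwise the third term drops by at least $\frac12+\frac12$.

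Apply Lemma \ref{lem:moves}. We claim that $L_\infty$ has no triangle. If it had one, let $Q$ be the class of triangles that can be reached from it through successive neighbors in $L_\infty$. This class is finite, since otherwise it would contain a connected finite set of size at least $1/\delta$. Its boundary $\partial Q$ is a non-zero $1$-cycle by assumption, and so has at least three edges. None of them has degree $1$, as no collapse is available. None has degree $2$, as both its triangles would belong to $Q$. So the move that deletes $Q$ is available, a contradiction.

By dominated convergence, $\lim e(L_n)=e(L_\infty)=\Psi(L_\infty)\leq(\frac12+\delta)\,t(L)$. For small $\delta$ and large $n$, the $1$-skeleton of $L_n$ is the required graph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cost}]
Fix $\eps>0$.

{\it We first discard superfluous triangles.}
Apply Lemma \ref{lem:moves} to $K$ with two kinds of moves: collapses, and the deletion of one triangle from a non-zero $2$-cycle, supported on the vertices of this cycle. We obtain $K=K_0\supset K_1\supset\cdots$. The limit $K_\infty$ has no non-zero $2$-cycle and no edge of degree one.

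The ends of every edge of $K$ are joined in $K_n$ by a path of at most $2^n$ edges. In particular $K_n$ is connected. Moreover $H_1(K_n;\Z/2)=0$ by induction on $n$. Indeed, a $1$-cycle $z$ of $K_{n+1}$ bounds a chain $c$ in $K_n$. After adding to $c$ some of the $2$-cycles used at this step, we may assume that it contains no triangle deleted by a move of the second kind. It contains no collapsed triangle either, because the collapsed edge would then appear in $z$.

Fix $n$ such that the triangles of $K_n$ outside $K_\infty$ have density less than $\eps$. Let $\mathcal B$ be the set of edges of degree zero in $K_n$. As $H_1(K_n;\Z/2)=0$, no edge of $\mathcal B$ lies on a cycle. So each of them disconnects $K_n$, and we call them \emph{bridges}.

{\it Next we thin out the edges that are not bridges.}
Apply Lemma \ref{lem:half} to the union of the triangles of $K_\infty$. Add to the resulting graph all vertices of $K$, and all sides of the triangles of $K_n$ outside $K_\infty$. We get a random graph $H$ with
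\[
e(H)\leq t(K)/2+4\eps,
\]
whose components have the same vertices as those of $K_n$ with its bridges removed.

{\it Finally we use one-endedness to dispense with most bridges.}
Choose a finite generating set of $G$ that contains a generating set of each $G_i$. A bridge $b$ divides the vertices of $K$ into two sides. An edge of $K$ that crosses this partition has its ends within $2^n$ steps of $b$ in $K_n$, so there are finitely many such edges. By Proposition \ref{prop:nerve}, the induced partition of $G$ is crossed by finitely many Cayley edges. Therefore it splits only finitely many cosets $gG_i$. Since $G_i$ has one end, it splits each of them into a finite and an infinite part. Let $w(b)<\infty$ be the largest size of these finite parts, with $w(b)=0$ if there are none.

As $e(K)<\infty$, there is $W$ such that the bridges with $w(b)>W$ have density less than $\eps$. Add them to $H$ to form $H'$. The components of $H'$ are the vertices of a tree whose edges are the remaining bridges.

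Fix a coset $Y=gG_i$. Orient each edge of this tree towards the side that contains $\phi(y)$ for all but at most $W$ elements $y\in Y$. As $Y$ is infinite, each vertex has at most one outgoing edge, so the tree has at most one sink. Start at the component containing some $\phi(y)$ and follow the outgoing edges. Suppose that this never ends. The subsets of $Y$ mapped behind the successive edges are non-empty, increasing and of size at most $W$, so they stabilize to a set $Y'$. A path in $K_n$ from $\phi(Y')$ to $\phi(Y\setminus Y')$ would then cross infinitely many bridges, which is absurd. So we reach the sink.

For $y\in Y$, let $\phi_i(y)$ be the vertex of $K$ at which we enter the sink when starting from $\phi(y)$, or $\phi(y)$ itself if it already lies there. This defines random maps $\phi_i:G\to G$, and $\phi_i$ sends each coset of $G_i$ into a single component of $H'$. Add to $H'$ the edges $\{g,\phi_i(g)\}$ and $\{g,ga_j\}$ for all $g$, $i$ and $j$, omitting loops. In the resulting random graph on $G$, any two elements of a coset $gG_i$ are connected, and $g$ is connected to $ga_j$. So this graph is connected. Its edges have density at most $m+r+t(K)/2+5\eps$, and $\eps$ was arbitrary.
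\end{proof}

\section{Exact values and a bound for the systolic area}

We now derive the two corollaries of Theorem \ref{th:main}.

\begin{proof}[Proof of Corollary \ref{cor:amalgam}]
Let $X$ be a surface amalgam, and let $D\geq2$ bound the total degree over each circle. Give every circle length $\eta$. Give every surface a hyperbolic metric with geodesic boundary for which the attaching maps are local isometries. Then $\Area(X)=2\pi|\chi(X)|$.

The universal cover is a tree of convex pieces of the hyperbolic plane glued along boundary lines, and each line lies in at least $2$ and at most $D$ pieces. It is a CAT$(-1)$ space in which these lines are convex. By the collar theorem \cite[Chapter 4]{Bus92}, distinct boundary lines of a piece are at distance at least $w$, where $w\to\infty$ as $\eta\to0$.

Fix a piece $P_0$ and a point $x\in P_0$. Along each line, label the pieces on the far side from $P_0$ by $1,\dots,D$, giving several labels to a piece if necessary. Given a sequence $(i_1,i_2,\dots)$ of labels, attach to $P_0$ the piece labeled $i_1$ along each of its lines, then the piece labeled $i_2$ along each new line, and so on. The union is a hyperbolic plane containing $P_0$. It is convex, because a path that leaves it across a line must come back across the same line. These planes cover $\tX$.

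The complement of a closed ball centered at $x$ is connected in each plane, and all these complements contain the part of $P_0$ outside the ball. So $\pi_1X$ is one-ended. The $\ell^2$-Euler--Poincar\'e formula \cite[Theorem 1.35]{Luc02} gives $b_1^{(2)}(\pi_1X)\geq|\chi(X)|$. Theorem \ref{th:main} now gives the lower bound in the corollary.

A piece reached after $n$ steps is at distance at least $(n-1)w$ from $x$. So $B(x,R)$ is covered by at most $D^{1+R/w}$ hyperbolic disks of radius $R$, and $h(X)\leq1+(\log D)/w$. Given $s>1$, we can therefore choose such metrics on $X_1,\dots,X_m$ with all entropies less than $s$. Let $\Sigma_i<\infty$ be the series \eqref{eq:series} for $X_i$. Join the base point of each $X_i$ to a new vertex by a segment of length $\ell$, and attach $r$ loops of length $\ell$ at this vertex. By the normal form in free products, the series \eqref{eq:series} for the resulting complex is at most
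\[
\sum_{n\geq0}\Big(e^{-2s\ell}\sum_i\Sigma_i+2re^{-s\ell}\Big)^n.
\]
This is finite for large $\ell$. So the complex has entropy at most $s$ and area $2\pi\sum|\chi(X_i)|$. Let $s$ tend to $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sys}]
We follow the entropy estimate of \cite{KS05}. Fix $\beta\in(0,1/2)$ and put $\alpha=(1-2\beta)/9$. The group $G$ has no free factor $\Z$. By \cite[Theorem 3.5 and Lemma 4.2]{RS08}, it is the fundamental group of a $2$-complex $X$ with systole $1$ and area $A$ arbitrarily close to $\Sys_1(G)$, in which every ball of radius $\alpha$ has area at least $\alpha^2/4$.

A maximal $2\alpha$-separated set has $N\leq4A/\alpha^2$ points. Cut a based loop into arcs of length at most $\beta$, and replace each subdivision point by a nearest point of this set. As $2\beta+8\alpha<1$, the resulting sequence determines the homotopy class of the loop. So $h(X)\leq(\log N)/\beta$. Theorem \ref{th:main} gives, in the limit,
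\[
2\pi\beta^2c\leq\Sys_1(G)\log^2\big(4\Sys_1(G)/\alpha^2\big).
\]
Hence either $\Sys_1(G)\geq c$ or $\Sys_1(G)\geq2\pi\beta^2c/\log^2(4c/\alpha^2)$. Let $c$ tend to infinity and then $\beta$ to $1/2$.
\end{proof}

\section{A linear bound for $k$-free groups}

Let $X$ be a $2$-complex whose fundamental group $G$ is $k$-free but not free, with $k\geq2$. In this last section we prove Theorem \ref{th:kfree}. All balls are now open.

For $c\in G\setminus\{1\}$ let $Z(c)$ be its centralizer. If $a,b\in Z(c)$, then $\langle a,c\rangle$ is a cyclic group $\langle a'\rangle$, and the free group $\langle a',b\rangle$ has non-trivial center and so is cyclic. Thus finitely generated subgroups of $Z(c)$ are cyclic, and $Z(c')=Z(c)$ for all non-trivial $c'\in Z(c)$. If $g$ normalizes $Z(c)$, then $gcg^{-1}$ commutes with $c$. The free group $\langle g,c\rangle$ is then cyclic, so $g\in Z(c)$.

As $G$ is not cyclic, it contains $\FF_2$. So $h(X)>0$, and we rescale so that $h(X)=1$. By \cite{KN07,Lim08}, a finite connected metric graph $\Gamma$ with first Betti number $j\geq2$ satisfies $h(\Gamma)\,\ell(\Gamma)\geq3(j-1)\log2$, where $\ell$ denotes length. If $\Gamma$ admits a $1$-Lipschitz $\pi_1$-injective map to $X$, then $h(\Gamma)\leq1$, and consequently
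\begin{equation}\label{eq:graph}
\ell(\Gamma)\geq2(j-1).
\end{equation}
Apply this to a bouquet of two loops. It shows that any two elements moving a point $x\in\tX$ by less than $1$ commute. If some non-trivial element does so, all such elements lie in a single centralizer, which we denote by $Z_x$.

\begin{lemma}\label{lem:rank}
Let $\Gamma$ be a finite connected graph with $n$ vertices, mapped to $X$ so that each edge has length at most $1/2$. If $1+n/3<k$, then the image of $\pi_1\Gamma$ is generated by at most $1+n/3$ elements.
\end{lemma}

\begin{proof}
Fix a spanning tree. Add to it a maximal set of edges such that the resulting subgraph is $\pi_1$-injective in $X$. Let $j$ be the number of these edges, and $H\simeq\FF_j$ the image group. Inequality \eqref{eq:graph} gives $(n-1+j)/2\geq2(j-1)$, that is, $j\leq1+n/3$. In particular $j<k$.

Every other edge defines an element $g$ for which the natural map $H\ast\Z\to\langle H,g\rangle$ is not injective. Let $H'\supset H$ be a free subgroup of rank at most $j$. Then $\langle H',g\rangle$ is free because $G$ is $k$-free, and the surjection $H'\ast\Z\to\langle H',g\rangle$ is not injective either. Finitely generated free groups are Hopfian, so $\langle H',g\rangle$ has rank at most $j$. We conclude by adding these elements one at a time.
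\end{proof}

Call a point $x\in X$ \emph{heavy} if $\Area B(x,1/8)>1/130$. Call a subset of $X$ \emph{small} if it lies in a ball of radius $1/8$.

\begin{proposition}\label{prop:cover}
The complex $X$ is covered by two families $\mathcal U$ and $\mathcal W$, each made of pairwise disjoint connected open sets. Every member of $\mathcal W$ is small, and every member of $\mathcal U$ is small or consists of heavy points.
\end{proposition}

\begin{proof}
Choose $\rho<1/8$ and $\eta>0$ with $\rho^2/2-\eta\rho>1/130$. Consider the compact sets $Y\subset X$ such that all components of $X\setminus Y$ are small, and measure them by their $1$-dimensional Hausdorff measure $\ell$. The $1$-skeleton of a fine subdivision is such a set. Choose $Y$ with $\ell(Y)$ within $\eta$ of the infimum.

For $y\in X$ and $u<\rho$, replacing $Y\cap B(y,u)$ by the sphere $S(y,u)$ gives another such set. Therefore
\[
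\ell(S(y,u))\geq\ell(Y\cap B(y,u))-\eta.
\]
Suppose that $y$ belongs to a component of $Y$ that lies in no ball of radius $\rho$. Then $\ell(Y\cap B(y,u))\geq u$, and the coarea formula gives $\Area B(y,\rho)\geq\rho^2/2-\eta\rho>1/130$.

For small $\tau>0$, each component of the open $\tau$-neighborhood of $Y$ lies in the open $(1/8-\rho)$-neighborhood of a single component of $Y$. Indeed, any Hausdorff limit of closures of such components as $\tau\to0$ is a connected subset of $Y$. Let $\mathcal U$ consist of these components, and $\mathcal W$ of the components of $X\setminus Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kfree}]
Let $P$ be a maximal set of heavy points at pairwise distance at least $1/4$, and put $N=\#P$. Then $N\leq130\Area(X)$. It suffices to show that $N\geq3k/4$, since $3/520>1/200$. Assume on the contrary that $4N/3<k$.

By Grushko's theorem, $G$ has a finitely generated free factor $G_1$ which is freely indecomposable and not free. We shall find a subgroup with at most $k$ generators that contains $G_1$. Such a subgroup is free, which is a contradiction.

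{\it We first let $G$ act on a tree.}
The components of the preimages of the members of $\mathcal U$ and $\mathcal W$ form a cover of $\tX$ by connected open sets, of multiplicity at most two. As $\tX$ is simply connected, its nerve is a tree $\mathcal T$. The group acts on $\mathcal T$ without inversions. Call a vertex \emph{small} if it lies over a small set, and \emph{large} otherwise. Every edge has a small end.

Let $\mathcal F\subset\mathcal T$ be the forest made of all the vertices and of the edges with non-trivial stabilizer. Contracting its components gives a tree with trivial edge stabilizers, in which $G_1$ fixes a vertex. So $G_1$ preserves a component of $\mathcal F$.

Let $W$ be a small vertex with $\Stab(W)\neq1$. It lies in a component $W^+$ of the preimage of a ball of radius $1/8$. This component is a union of balls $B(w,1/8)$ whose centers form one orbit of $\Stab(W^+)$. For each such center $w$, the group $\Stab(W^+)$ is generated by elements that move $w$ by less than $1/4$. Therefore $\Stab(W)$ lies in a centralizer $Z_W$, and every point of $W$ is moved by less than $1/2$ by some non-trivial element of $Z_W$.

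{\it Next we map $\mathcal F$ to a graph with few orbits of edges.}
Let $\widetilde P\subset\tX$ be the preimage of $P$. Form a graph $\Lambda$ on $\widetilde P$ by joining points at distance less than $1/2$. A large vertex $U$ is connected and is covered by the balls $B(p,1/4)$, $p\in\widetilde P$. So the centers of those balls that meet $U$ lie in one component $[U]$ of $\Lambda$.

Define a graph $\Lambda'$ with two kinds of vertices: the components of $\Lambda$, and the subgroups $Z(c)$. For each $p\in\widetilde P$ at which $Z_p$ is defined, put an edge between the component of $p$ and $Z_p$. The group $G$ acts on $\Lambda'$ with at most $N$ orbits of edges.

Send each large vertex $U$ to $[U]$, and each small vertex $W$ with non-trivial stabilizer to $Z_W$. This assignment is equivariant. Consider an edge of $\mathcal F$. If both its ends are small, their stabilizers share a non-trivial element, so they have the same image. If its ends are a small $W$ and a large $U$, choose $x\in U\cap W$ and $p\in\widetilde P$ with $d(x,p)<1/4$. Some non-trivial element of $Z_W$ moves $p$ by less than $1$. Hence $Z_p=Z_W$, and the two images are adjacent. It follows that $G_1$ preserves a component of $\Lambda'$.

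{\it Finally we count generators.}
Let $J\supset G_1$ be the stabilizer of this component. Say that $J$ acts on it with $v_1$ and $v_2$ orbits of vertices of the two kinds, and $q\leq N$ orbits of edges. Then $J$ is generated by the stabilizers of one vertex in each orbit and by $q-v_1-v_2+1$ further elements \cite[\S I.4.1]{Ser80}.

The orbits of the first kind correspond to distinct components of the finite graph $\Lambda/G$. Their numbers of vertices $n_1,\dots,n_{v_1}$ sum to at most $N$. Map the edges of these components to $X$ by projecting shortest paths. The stabilizers are the images of their fundamental groups. If $v_1\geq1$ then $N\geq1$, and so $1+n_i/3\leq4N/3<k$. By Lemma \ref{lem:rank}, the $i$-th stabilizer is generated by at most $1+n_i/3$ elements.

The stabilizer of a vertex $Z(c)$ is $Z(c)$ itself. As $G_1$ is finitely generated, it remains in the subgroup generated when each of these $v_2$ stabilizers is replaced by a suitable cyclic subgroup. So $G_1$ lies in a subgroup with at most
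\[
\Big(v_1+\frac N3\Big)+v_2+(q-v_1-v_2+1)\leq1+\frac{4N}3<k+1
\]
generators, as required.
\end{proof}

\end{document}
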